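\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Schr\"odinger operators with matrix potentials. The local Szeg\H{o} condition and the converse of the $L^2$-conjecture.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that the spectral density of a matrix Schr\"odinger operator has a locally integrable logarithm on an open set of energies if and only if, for each compact part of this set, the potential is the sum of a square integrable potential and a potential which is reflectionless there. No decay is assumed. For potentials in $L^q$ with finite $q$ the criterion is made explicit. For potentials in $L^4$ it says that the Fourier transform is locally square integrable at the resonant frequencies, and the exponent $4$ cannot be increased.
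\end{abstract}

\textbf{1. Introduction.} This paper gives a necessary and sufficient form of the spectral $L^2$-conjecture. Let
\begin{equation*}
H\psi=-\psi''+v(x)\psi,\qquad x\ge 0,\qquad \psi'(0)=0,
\end{equation*}
be the Schr\"odinger operator on $\mathbb{C}^n$-valued functions. By a potential we always mean a Hermitian $n\times n$ matrix function such that
\begin{equation}
\sup_x\int_x^{x+1}\|v(s)\|^2ds<\infty . \label{B}
\end{equation}
Let $h(\lambda)$ be the density of the absolutely continuous (a.c.) part of the $n\times n$ spectral measure of $H$. We say that the \emph{Szeg\H{o} condition} holds on an open set $\Omega\subset\R$ if
\begin{equation}
\ln\det h\in L^1_{\rm loc}(\Omega). \label{S}
\end{equation}
In this case the a.c. spectrum has multiplicity $n$ at almost every point of $\Omega$. Condition (\ref{S}) is stronger than the latter property. It is the form in which trace identities produce a.c. spectrum, and it is (\ref{S}) that will be characterized.

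The $L^2$-conjecture for scalar potentials was proved by Deift and Killip \cite{dk}. Random examples \cite{ku} show that the exponent $2$ is optimal. Slower decay is admissible when the potential has some additional structure. Molchanov, Novitskii and Vainberg \cite{mnv} treated scalar potentials with
\begin{equation}
v\in L^{s+1},\qquad v^{(s-1)}\in L^2 \label{J}
\end{equation}
for an integer $s\ge1$, and Molchanov and Vainberg \cite{mv} extended this to matrix potentials. Killip \cite{k} treated $L^2$ perturbations of periodic potentials, and also potentials in $L^3$ whose Fourier transform is square integrable on an interval. Slowly varying and oscillating coefficients were studied in \cite{de}, \cite{lu}; see also the survey \cite{dks}. (The multidimensional version of the conjecture has recently been disproved \cite{by}.)

Converse statements are known when a weighted integral of $\ln h$ over the \emph{whole} spectrum is finite, usually together with conditions on the eigenvalues. Such are the theorems of Killip and Simon \cite{ks}, their periodic and finite gap versions \cite{daks}, \cite{y}, the results with polynomial weights \cite{npvy}, \cite{gz}, and the theorem of Bessonov and Denisov \cite{bd} on canonical systems. They do not apply if $h$ is known only on an interval and the rest of the spectrum is arbitrary. The closest result in that situation is Remling's theorem \cite{r}, which continues Kotani's theory (see \cite{kos} for matrices). It says that all limit points of the shifts of a scalar potential are reflectionless on the a.c. spectrum. This necessary condition is far from sufficient, since every decaying potential satisfies it.

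We shall prove that (\ref{S}) holds \emph{if and only if for each compact $K\subset\Omega$}
\begin{equation}
v=w+u\ \text{ on }\R_+,\qquad w\text{ is reflectionless on }K,\qquad u\in L^2(\R_+) \label{dec}
\end{equation}
(Theorem \ref{main}). Thus square integrability, measured from a reflectionless background, is the only mechanism which leads to (\ref{S}). The main point is the necessity of (\ref{dec}). To our knowledge it is new even for $n=1$.

For decaying potentials the criterion can be computed. If $v\in L^{2p}$, then (\ref{S}) is equivalent to a square integrability condition on explicit polynomials in $v$ of degree $p-1$ (Theorem \ref{born}). In particular, if $v\in L^4$ and $\Omega\subset(0,\infty)$, then
\begin{equation*}
\ln\det h\in L^1_{\rm loc}(\Omega)\iff \widehat v\in L^2_{\rm loc}(\{\xi:\ \xi^2/4\in\Omega\})
\end{equation*}
(Theorem \ref{four}). This replaces the exponent $3$ in \cite{k} by the optimal exponent $4$ and adds the converse. A related equivalence on the unit circle, for polynomial weights, is due to Golinskii and Zlato\v{s} \cite{gz}. Finally, (\ref{J}) can be weakened to the requirement that $v\in L^q$ for some finite $q\ge2$ and $\widehat v$ is square integrable outside every neighborhood of the origin (Theorem \ref{sums}).

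The scheme of the proof is as follows. The local entropy of a potential is nonnegative, and its second variation is bounded. Hence its gradient is square integrable whenever the entropy is finite. This gradient measures the jump of Green's matrix across the real axis. After the jump is subtracted, we get a solution of the Riccati equation which is analytic across $\Omega$, but only up to an $L^2$ error. The error is then removed by Newton's method, at the cost of an $L^2$ change of the potential.

Several tools are borrowed. The local use of the perturbation determinant follows \cite{k}, and the proof that (\ref{dec}) is sufficient is close to that paper. The $H^{-1}$ estimates for the diagonal of Green's matrix follow Killip and Visan \cite{kv}. The linearized equation is solved by a variant of the expansion in squared eigenfunctions \cite{ka}. Iteration in shrinking complex domains is Kolmogorov's device, applied to Schr\"odinger operators in \cite{ds}.

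Section 2 contains preliminary facts, and section 3 deals with the entropy. The potential $w$ is constructed in sections 4 and 5. The main results are stated and proved in section 6.

\medskip
\textbf{2. Weyl matrices. Green's matrix.} In this section $v$ is given on the whole axis. We write $y=\im z$, $\im B=(B-B^*)/2i$ and $F^\sharp(z)=F(\bar z)^*$. The norms in $L^q$ and $H^{-1}(\R)$ are denoted by $\|\cdot\|_q$ and $\|\cdot\|_{-1}$. In all estimates $z$ belongs to a bounded set.

For non-real $z$ the equation $-\psi''+v\psi=z\psi$ has invertible matrix solutions $\psi_\pm$ which are square integrable at $\pm\infty$. The Weyl matrices $m_\pm(x,z)=\pm\psi_\pm'\psi_\pm^{-1}$ are analytic in $z$. They satisfy $m_\pm^\sharp=m_\pm$, and $\im m_\pm>0$ for $y>0$. Both $m_+$ and $-m_-$ solve the Riccati equation
\begin{equation}
M'+M^2=v-z. \label{R}
\end{equation}
The diagonal of Green's matrix of the operator on the axis is
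$G(x,z)=-(m_++m_-)^{-1}$. From (\ref{R}) one gets
\begin{equation}
G'=I+m_+G+Gm_+=-I-m_-G-Gm_- . \label{G}
\end{equation}

If $\psi_+(x,i)=I$, then $\im m_+(x,i)=\int_x^\infty\psi_+^*\psi_+\ge c(I+m_+^*m_+)$, because by (\ref{B}) the $L^2$ norm of a solution over a unit interval dominates its Cauchy data. The same is true for $m_-$. So at $z=i$ the matrices $m_\pm$, $G$ are bounded and have imaginary parts bounded from below. The Herglotz representation now gives, uniformly in $x$,
\begin{equation}
\|F\|\le C|y|^{-1},\qquad y^{-1}\im F\ge c>0\qquad\text{for }F=m_+,\ m_-,\ G. \label{est}
\end{equation}

Let $F$ be any analytic matrix function with $\im F>0$ in the upper half plane. Then $\ln\det F$ has a bounded imaginary part, and therefore
\begin{equation}
\ln|\det F(\lambda+iy)|\to\ln|\det F(\lambda+i0)|\quad\text{in }L^1_{\rm loc}(\R),\qquad y\downarrow0. \label{out}
\end{equation}
A potential is called \emph{reflectionless} on a set $K$ if
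\begin{equation*}
m_+(0,\lambda+i0)=-m_-(0,\lambda+i0)^*\quad\text{for a.e. }\lambda\in K.
\end{equation*}
For example, scalar periodic potentials are reflectionless on their spectra.

The next two lemmas are standard.

\begin{lemma}\label{bv}
Let $D$ be a disc centered on $\R$. Let $F$ be analytic in $D\setminus\R$, with values in a Banach space, and let $\|F(z)\|\le|y|^{-N}$.

(a) For $\phi\in C_0^\infty(D\cap\R)$ the limits $\int\phi(\lambda)F(\lambda\pm i0)d\lambda$ exist and do not exceed $C\|\phi\|_{C^{N+1}}$ in norm.

(b) If these two limits coincide for all $\phi$, then $F$ is analytic in $D$, and $\|F\|\le C$ on any compact subset of $D$.

The constants depend only on $N$, $D$ and the support of $\phi$ or the compact subset.
\end{lemma}

\textbf{Proof.} The primitives of $F$ of order $N+1$ in the two half discs are continuous up to the diameter. Integration by parts gives (a). In case (b) the primitives differ on the diameter by a polynomial, and Morera's theorem applies. To get the bound, apply the maximum principle to $(z-a)^N(z-b)^NF(z)$ in a smaller disc with diameter $[a,b]$. On its boundary $|z-a||z-b|=(b-a)|y|$. \qed

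Put $\Lambda=(1-d^2/dx^2)^{1/2}$, and denote the Schatten classes by $\fS_q$. Let $R_u(z)$ and $G_u(x,z)$ be the resolvent and the diagonal of Green's matrix for the potential $v+u$.

\begin{lemma}\label{hs}
If $B\in\fS_2$, then the diagonal of the kernel of $\Lambda^{-1}B\Lambda^{-1}$ has $H^1$ norm at most $C\|B\|_{\fS_2}$. If $u\in L^2$ is Hermitian and $\|u\|_{-1}\le a$, then
\begin{equation}
\|\Lambda R_u(z)\Lambda\|\le C|y|^{-1},\qquad \|G_u(\cdot,z)-G(\cdot,z)\|_{H^1}\le C|y|^{-2}\|u\|_{-1}, \label{lip}
\end{equation}
where $C$ depends on $v$ and $a$.
\end{lemma}

\textbf{Proof.} For any matrix function $u$, a computation in Fourier variables gives $\|\Lambda^{-1}u\Lambda^{-1}\|_{\fS_2}\le C\|u\|_{-1}$. The pairing of $u$ with the diagonal in question equals ${\rm Tr}(\Lambda^{-1}u\Lambda^{-1}B)$. So the first statement follows by duality.

Next, $|(u\psi,\psi)|\le C\|u\|_{-1}\|\psi\|_\infty\|\psi\|_{H^1}$. Together with (\ref{B}) this gives $|((v+u)\psi,\psi)|\le\frac12\|\psi'\|_2^2+C\|\psi\|_2^2$, which implies the first bound in (\ref{lip}). The second one follows from $R_u-R_0=-R_uuR_0$ and the first statement. \qed

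For $\phi\in C_0^\infty(\R)$ we put
\begin{equation}
g_\phi(x)=\frac12\lim_{y\downarrow0}\int\phi(\lambda)\,[G(x,\lambda+iy)+G(x,\lambda-iy)]\,d\lambda . \label{g}
\end{equation}
By (\ref{G}), (\ref{est}) and Lemma \ref{bv}, the limit exists in the space $C^1_b$ of functions which are bounded together with their first derivatives. If $\phi$ is real, $g_\phi$ is Hermitian.

\medskip
\textbf{3. Spectral measure. Variation of the entropy.} In this section $m_\pm$ without arguments stands for $m_\pm(0,\lambda+i0)$. The density of the spectral measure of $H$ is $h=\pi^{-1}\im(-m_+^{-1})$. By (\ref{out}), condition (\ref{S}) is equivalent to
\begin{equation*}
\ln\det\im m_+\in L^1_{\rm loc}(\Omega).
\end{equation*}
For a potential on the axis and $0\le\phi\in C_0^\infty(\R)$ we define the entropy
\begin{equation*}
E_\phi(v)=\int\phi(\lambda)T(\lambda)d\lambda,\qquad T=\ln\frac{|\det(m_++m_-)|^2}{\det(2\im m_+)\det(2\im m_-)} .
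\end{equation*}
We have $|\det B|\ge\det\im B$ if $\im B\ge0$, and $\det(B_1+B_2)^2\ge4^n\det B_1\det B_2$ if $B_1,B_2\ge0$. Hence $0\le T\le\infty$.

\begin{lemma}\label{var}
Let $E_\phi(v)<\infty$. Then for all Hermitian $u\in C_0^\infty(0,\infty)$ with $\|u\|_{-1}\le a$,
\begin{equation}
\Big|E_\phi(v+u)-E_\phi(v)-2\int\tr(ug_\phi)dx\Big|\le C(v,\phi,a)\|u\|_{-1}^2 . \label{taylor}
\end{equation}
\end{lemma}

\textbf{Proof.} Let $u$ be supported in $(0,L)$. Consider the potentials $v+\tau u$, $0\le\tau\le1$. They all have the same $m_-(0,z)$ and the same $m_+(L,z)$. Normalize $\psi_+$ by $\psi_+(L,z)=I$ and put
\begin{equation*}
d_\tau(z)=\det\big(m_+(0,z)+m_-(0,z)\big)\det\psi_+(0,z).
\end{equation*}

Let $\varphi$ be the matrix solution with $\varphi(0)=0$, $\varphi'(0)=I$. Conservation of the Wronskian gives
\begin{equation*}
\psi_+(0,z)=-\varphi^\sharp(L,z)\big[m_+(L,z)-(\varphi'\varphi^{-1})(L,z)\big].
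\end{equation*}
The first factor is entire, and the bracket has a positive imaginary part for $y>0$. By (\ref{out}), $\ln|d_\tau(\lambda+iy)|$ converges to its boundary values in $L^1_{\rm loc}$.

For real energies the matrix $\psi_+^*(\im m_+)\psi_+$ is the same at $x=0$ and at $x=L$. Therefore $T-2\ln|d_\tau|$ does not depend on $\tau$, and
\begin{equation}
E_\phi(v+u)-E_\phi(v)=2\lim_{y\downarrow0}\int\phi(\lambda)\ln\Big|\frac{d_1}{d_0}(\lambda+iy)\Big|d\lambda . \label{step}
\end{equation}

Let $y>0$ and $\dot m=\partial_\tau m_+(x,z)$. Then $\dot m'=u-m_+\dot m-\dot mm_+$ and $\dot m(L)=0$. By (\ref{G}), $(\tr G_{\tau u}\dot m)'=\tr\dot m+\tr(uG_{\tau u})$. Since $\ln\det\psi_+(0)=-\int_0^L\tr m_+dx$, we obtain
\begin{equation*}
\partial_\tau\ln d_\tau=-\tr(G_{\tau u}\dot m)(0)-\int_0^L\tr\dot m\,dx=\int\tr(uG_{\tau u})dx .
\end{equation*}
By (\ref{lip}), $\ln(d_1/d_0)=\int\tr(uG)dx+F(z)$, where $F$ is analytic and $|F|\le Cy^{-2}\|u\|_{-1}^2$. We substitute this in (\ref{step}) and apply Lemma \ref{bv}(a) to $F$. \qed

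\begin{lemma}\label{grad}
Let (\ref{S}) hold on $\Omega\subset(0,\infty)$, and let $v$ be extended by zero to $x<0$. Then $g_\phi\in H^1(\R_+)$ for all $\phi\in C_0^\infty(\Omega)$.
\end{lemma}

\textbf{Proof.} By linearity we may assume that $\phi\ge0$. Now $m_-=i\sqrt\lambda\,I$, so $E_\phi(v)<\infty$ by (\ref{S}) and (\ref{out}). Since $E_\phi(v\pm u)\ge0$, it follows from (\ref{taylor}) that
\begin{equation*}
2\Big|\int\tr(ug_\phi)dx\Big|\le E_\phi(v)+C\qquad\text{if }\|u\|_{-1}\le1 .
\end{equation*}
Take $u=\eta$ and $u=\eta'$, where $\eta\in C_0^\infty(0,\infty)$ is Hermitian and $\|\eta\|_2\le1$. This shows that $g_\phi$ and $g_\phi'$ belong to $L^2(\R_+)$. \qed

\begin{lemma}\label{suff}
Let $w$ be reflectionless on an open interval $\Omega$, and let $v-w\in L^2(\R_+)$. Then $v$ satisfies (\ref{S}) on $\Omega$.
\end{lemma}

\textbf{Proof.} For the potential $w$ we have $m_++m_-=2i\im m_+=2i\im m_-$ a.e. on $\Omega$. So $\ln\det\im m_-\in L^1_{\rm loc}(\Omega)$ by (\ref{out}), and $E_\phi(w)=0$ for $0\le\phi\in C_0^\infty(\Omega)$. This is the minimum of $E_\phi$. Hence the linear term in (\ref{taylor}) vanishes at $w$.

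Choose Hermitian $u_j\in C_0^\infty(0,\infty)$ converging to $v-w$ in $L^2(\R_+)$. Then $E_\phi(w+u_j)\le C$. The matrix $m_-(0,z)$ does not depend on $j$. By (\ref{lip}), the matrices $m_+(0,z)$ for $w+u_j$ converge to the one for $v$. Thus the measures $\nu_j$ in their Herglotz representations converge weakly to the corresponding measure $\nu$. Let $h_j=\pi^{-1}\im m_+$ be the density of $\nu_j$.

Since $|\det(m_++m_-)|\ge\det\im m_-$, we have
\begin{equation*}
-\ln\det h_j\le T-\ln\det\im m_-+C .
\end{equation*}
The integrals $\int\phi\|h_j\|d\lambda$ are bounded. Therefore $\int\phi\,\Theta(h_j)d\lambda\le C$, where $\Theta(B)=\ln^+\|B^{-1}\|$. The function $\Theta$ is nonnegative, convex and decreasing on nonnegative matrices. If $\phi=1$ near a compact interval $K$ and $t$ is small, Jensen's inequality gives
\begin{equation*}
\int_K\Theta\Big(\frac{\nu_j[\lambda-t,\lambda+t]}{2t}\Big)d\lambda\le C .
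\end{equation*}
We let $j\to\infty$, then $t\to0$, and use Fatou's lemma twice. It follows that $\Theta(\im m_+)\in L^1(K)$ for the potential $v$. Since $\|\im m_+\|\in L^1(K)$, this proves (\ref{S}). \qed

\textbf{4. Approximate solutions of the Riccati equation.} From now on $D$ denotes a finite union of open discs centered on $\R$ and having disjoint closures. Let $M(x,z)$, $x\ge x_0$, $z\in D$, be a matrix function which is locally absolutely continuous in $x$ and analytic in $z$. Its \emph{residual} is
\begin{equation*}
r=M'+M^2+z-v .
\end{equation*}
We call $M$ an \emph{approximate solution} of (\ref{R}) in $D$ if, for some constant $A$,
\begin{equation}
\|M\|\le A,\qquad \im M\ge A^{-1},\qquad \sup_{z\in D}\|r(\cdot,z)\|_{L^2(x_0,\infty)}<\infty . \label{A}
\end{equation}
Note that $\im M$ has to be positive on both sides of the real axis.

\begin{lemma}\label{appr}
Let $g_\phi\in H^1(\R_+)$ for all $\phi\in C_0^\infty(\Omega)$, and let $\overline D\cap\R\subset\Omega$. Then (\ref{R}) has an approximate solution in $D$.
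\end{lemma}

\textbf{Proof.} It is enough to consider one disc. We start with a slightly larger disc and shrink it finitely many times without changing the notation. The exponent $N$ may change from line to line. Put
\begin{equation*}
(\cM,\cG)=(m_+,G)\ \text{ for }y>0,\qquad(\cM,\cG)=(-m_-,-G)\ \text{ for }y<0 .
\end{equation*}
In both half planes $\cM$ solves (\ref{R}), and by (\ref{G}), (\ref{est}),
\begin{equation}
\cG\cM+\cM\cG=\cG'-I,\qquad \im\cM\ge c|y|,\qquad\im\cG\ge c|y| . \label{syl}
\end{equation}

The following remark will be used twice. Let $F(x,z)$ be bounded and analytic in $z\in D$. Suppose that $F-\cG$ or $F-\cM$ tends to zero as $x\to\infty$ for each non-real $z$. Then $\im F\ge c'>0$ in any smaller disc for all large $x$. Indeed, the imaginary part of every limit of $F(x_j,\cdot)$, $x_j\to\infty$, is at least $c|y|$. By Harnack's inequality it is bounded from below in the smaller disc, uniformly over all such limits. The remark now follows from Montel's theorem.

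By (\ref{g}), the jump of $\cG$ across the real axis is the distribution $\phi\mapsto2g_\phi$. Take $\chi\in C_0^\infty(\Omega)$ equal to one near $\overline D\cap\R$, and form the Cauchy integral of the localized jump:
\begin{equation*}
\rho(x,z)=\frac1{\pi i}\,g_{\phi_z}(x),\qquad\phi_z(\lambda)=\frac{\chi(\lambda)}{\lambda-z}.
\end{equation*}
The map $\phi\mapsto g_\phi$ is continuous into $C_b^1$. By the closed graph theorem it is also continuous into $H^1(\R_+)$. Hence
\begin{equation*}
\|\rho(\cdot,z)\|_{C^1_b}+\|\rho(\cdot,z)\|_{H^1(\R_+)}\le C|y|^{-N}.
\end{equation*}
The function $G_*=\cG-\rho$ has no jump in $D$. By Lemma \ref{bv}(b), it is analytic and bounded in $D$ as a function with values in $C_b^1$. Since $\rho\to0$ as $x\to\infty$, the remark gives $\im G_*\ge c'$ for $x\ge x_0$.

For these $x$ the map $Y\mapsto G_*Y+YG_*$ has imaginary part at least $2c'$ with respect to the Hilbert--Schmidt product. So its inverse is bounded. Define $M_*$ by
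\begin{equation*}
G_*M_*+M_*G_*=G_*'-I .
\end{equation*}
Then $M_*$ is bounded and analytic in $z\in D$. By (\ref{syl}),
\begin{equation*}
G_*(M_*-\cM)+(M_*-\cM)G_*=\rho\cM+\cM\rho-\rho' .
\end{equation*}
Thus $\|M_*-\cM\|_{L^2(x_0,\infty)}\le C|y|^{-N}$.

It remains to gain a derivative in $x$. Let $M$ be the solution of
\begin{equation*}
M'+M=v-z+M_*-M_*^2,\qquad M(x_0,z)=0 .
\end{equation*}
It is analytic in $z$, and it is bounded by (\ref{B}). The difference $\eta=M-\cM$ satisfies $\eta'+\eta=(M_*-\cM)-(M_*^2-\cM^2)$. Hence $\|\eta\|_{H^1(x_0,\infty)}\le C|y|^{-N}$. In particular $\eta\to0$ as $x\to\infty$, and by the remark $\im M\ge c'$ for large $x$.

The residual of $M$ equals $r=(M_*-M)+(M^2-M_*^2)$. It is bounded and analytic in $z\in D$, and $\|r\|_{L^2(x_0,\infty)}\le C|y|^{-N}$. We apply Lemma \ref{bv}(b) in the spaces $L^2(x_0,x_1)$ and let $x_1\to\infty$. This gives the last bound in (\ref{A}). Finally we increase $x_0$ so that the second bound holds. \qed

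\textbf{5. Removal of the reflection.} Let $D_\delta$ be obtained from $D$ by decreasing all radii by $\delta$. The next lemma is one step of Newton's method. The norms in it are taken with respect to $x\in\R$, and the bounds are uniform in $z$.

\begin{lemma}\label{newton}
Let $M$ satisfy (\ref{A}) on the whole axis, and let $\|r\|_2\le\varepsilon$ in $D$. Let $\delta$ be less than a quarter of each radius, and let $\varepsilon\le\min(\delta,1/2)$. Then there exist a Hermitian function $q(x)$ and a function $\mu(x,z)$, locally absolutely continuous in $x$ and analytic in $z\in D_{2\delta}$, such that
\begin{equation*}
\|q\|_2\le C\varepsilon^{1/2},\qquad\|\mu\|_\infty\le C\varepsilon\delta^{-1},\qquad\|\widetilde r\|_2\le C\varepsilon^{3/2}\delta^{-2}.
\end{equation*}
Here $\widetilde r$ is the residual of $M-\mu$ for the potential $v+q$. The constant depends only on $A$, the number of discs, and upper and lower bounds for their radii.
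\end{lemma}

\textbf{Proof.} Put $\cL\mu=\mu'+M\mu+\mu M$, where $M=M(x,z)$. Then
\begin{equation}
\widetilde r=r-\cL\mu-q+\mu^2 . \label{new}
\end{equation}
So we have to solve $\cL\mu=r-q$ up to a small error, with $q$ Hermitian and independent of $z$.

The function $M^\sharp$ has the residual $r^\sharp$, and $\im M^\sharp\le-A^{-1}$. Hence $\Delta=M-M^\sharp$ has a bounded inverse. Put $S=\Delta^{-1}r\Delta^{-1}$. This is an analytic function in $D$ with values in $L^2$, and $\|S\|_2\le C\varepsilon$. Let $\Gamma$ be the positively oriented boundary of $D_\delta$, and let $\Gamma'=\{\zeta\in\Gamma:|\im\zeta|\ge\varepsilon\}$.

\emph{An auxiliary equation.} For $\zeta\in\Gamma'$ we solve
\begin{equation}
X'=M^\sharp X+XM^\sharp+S, \label{X}
\end{equation}
where the coefficients are taken at the point $\zeta$. Put $Q=-\im M^\sharp$, so that $A^{-1}\le Q\le A$. The imaginary part of the equation for $M^\sharp$ can be written in two ways:
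\begin{equation*}
Q'+(M^\sharp)^*Q+QM^\sharp=Q'+M^\sharp Q+Q(M^\sharp)^*=\im\zeta-\im r^\sharp .
\end{equation*}
Thus $(f^*Qf)'=f^*(\im\zeta-\im r^\sharp)f$ for column solutions of $f'=M^\sharp f$. The analogous identity holds for row solutions of $f'=fM^\sharp$. Solutions of the homogeneous equation (\ref{X}) are sums of products of such columns and rows. We move to the left if $\im\zeta>0$, and to the right if $\im\zeta<0$. Then the propagator of (\ref{X}) over a distance $\ell$ has norm at most
\begin{equation*}
A^2\exp\big(-|\im\zeta|\ell/A+A\varepsilon\sqrt\ell\,\big)\le C\exp\big(-|\im\zeta|\ell/2A\big),
\end{equation*}
since $|\im\zeta|\ge\varepsilon$. Duhamel's formula and Young's inequality give a solution with
\begin{equation*}
\|X\|_2\le C\varepsilon|\im\zeta|^{-1},\qquad\|X\|_\infty\le C\varepsilon|\im\zeta|^{-1/2}.
\end{equation*}
Consequently,
\begin{equation}
\int_{\Gamma'}\|X\|_2|d\zeta|\le C\varepsilon\ln\frac1\varepsilon,\qquad\int_{\Gamma'}\|X\|_\infty|d\zeta|\le C\varepsilon . \label{Xest}
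\end{equation}

\emph{An identity.} Let $(P,Y,\Sigma)$ be one of the triples $(M^\sharp,X,S)$ and $(M,X^\sharp,S^\sharp)$, taken at the point $\zeta\in\Gamma'$. In both cases $Y'=PY+YP+\Sigma$. For $z\in D_{2\delta}$ put $B=M(z)-P(\zeta)$. Let $\sigma$ be the difference of the residuals of $M(z)$ and $P(\zeta)$, so that $\|\sigma\|_2\le2\varepsilon$. Then
\begin{equation*}
B'=\zeta-z+\sigma-MB-BP=\zeta-z+\sigma-BM-PB .
\end{equation*}
We use the first expression for the left factor of $BYB$ and the second one for the right factor. This gives
\begin{equation*}
\cL(BYB)=(\zeta-z)(YB+BY)+B\Sigma B+\sigma YB+BY\sigma .
\end{equation*}
Also $YB+BY=\cL Y-\Sigma-2(PY+YP)$. Therefore
\begin{equation}
\cL\Big(\frac{BYB}{\zeta-z}-Y\Big)=\frac{B\Sigma B}{\zeta-z}-\Sigma-2(PY+YP)+\frac{\sigma YB+BY\sigma}{\zeta-z}. \label{id}
\end{equation}

\emph{The correction.} Let $\mu$ be the sum over the two triples of the integrals
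\begin{equation*}
\frac1{2\pi i}\int_{\Gamma'}\Big(\frac{BYB}{\zeta-z}-Y\Big)d\zeta .
\end{equation*}
It is analytic in $D_{2\delta}$. By (\ref{Xest}), $\|\mu\|_\infty\le C\varepsilon\delta^{-1}$ and $\|\mu\|_2\le C\delta^{-1}\varepsilon\ln(1/\varepsilon)$.

We integrate (\ref{id}) term by term. The last term contributes $O(\varepsilon^2/\delta)$ in $L^2$, again by (\ref{Xest}). In the first two terms we may replace $\Gamma'$ by $\Gamma$ with an error of the same order, because $\Gamma\setminus\Gamma'$ has length $O(\varepsilon)$. The functions $B$ and $\Sigma$ are analytic in $\zeta\in D$. By Cauchy's formula these two terms give the value of $B\Sigma B$ at $\zeta=z$. For the first triple this value is $\Delta S\Delta=r$. For the second triple it is zero, since $B$ vanishes at $\zeta=z$.

The third term does not depend on $z$. For the first triple it gives $-2Z$, where
\begin{equation*}
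Z=\frac1{2\pi i}\int_{\Gamma'}(M^\sharp X+XM^\sharp)\,d\zeta .
\end{equation*}
For the second triple it gives $-2Z^*$, because complex conjugation maps $\Gamma'$ onto itself and reverses the orientation. Thus, with the Hermitian function $q=2(Z+Z^*)$,
\begin{equation*}
\|\cL\mu-r+q\|_2\le C\varepsilon^2/\delta .
\end{equation*}
It remains to use (\ref{new}), (\ref{Xest}) and the bound $\|\mu^2\|_2\le\|\mu\|_\infty\|\mu\|_2$. \qed

\begin{theorem}\label{exact}
Let (\ref{R}) have an approximate solution in $D$, and let $K\subset D\cap\R$ be compact. Then there is a potential $w$ on the axis which is reflectionless on a neighborhood of $K$ and satisfies $v-w\in L^2(\R_+)$.
\end{theorem}

\textbf{Proof.} We first pass to the whole axis and make the residual small. Shrink $D$ slightly. By (\ref{B}) and (\ref{A}), the shifts of $M$ in $x$ are equicontinuous. So there is a sequence $x_j\to\infty$ such that $v(x_j+\cdot)\to v_\infty$ weakly in $L^2_{\rm loc}$ and $M(x_j+x,z)\to M_\infty(x,z)$, locally uniformly in $x$ and uniformly in $z\in D$. Moreover, $\|r(\cdot,z)\|_{L^2(x_j,\infty)}\to0$ uniformly in $z\in D$, by Cauchy's formula and dominated convergence. Hence $M_\infty$ is an exact solution of (\ref{R}) on the axis for the potential $v_\infty$.

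Put $v_0=v$, $M_0=M$ for $x\ge x_j$. For $x<x_j$ put
\begin{equation*}
v_0(x)=v_\infty(x-x_j),\qquad M_0(x,z)=M_\infty(x-x_j,z)+e^{x-x_j}\big[M(x_j,z)-M_\infty(0,z)\big].
\end{equation*}
If $j$ is large, $M_0$ satisfies (\ref{A}) on the axis for the potential $v_0$, with the constant $2A$. Its residual is smaller in $L^2$ than any prescribed $\varepsilon_0$. Clearly $v-v_0\in L^2(\R_+)$.

Choose $\delta_0$ so that $K\subset D_{4\delta_0}$ and all radii exceed $8\delta_0$. We apply Lemma \ref{newton} repeatedly, with the constant $4A$ and with
\begin{equation*}
\delta_l=2^{-l}\delta_0,\qquad\varepsilon_l=16^{-l}\varepsilon_0,\qquad l=0,1,2,\dots
\end{equation*}
This is possible if $\varepsilon_0$ is small. Indeed,
$C\varepsilon_l^{3/2}\delta_l^{-2}=C\varepsilon_0^{1/2}\delta_0^{-2}\varepsilon_l\le\varepsilon_{l+1}$,
and the total change of $M_0$ is at most $C\sum\varepsilon_l/\delta_l\le C'\varepsilon_0/\delta_0$. The corrections $q$ are summable in $L^2$. In the limit we get a potential $w$ with $w-v_0\in L^2(\R)$ and a function $M$ on $\R\times D_{4\delta_0}$. This function is analytic in $z$ and satisfies $\|M\|\le4A$, $\im M\ge(4A)^{-1}$. Passing to the limit in the integrated equation, we see that $M'+M^2=w-z$.

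Let $\psi'=M\psi$, $\psi(0)=I$. Then $-\psi''+w\psi=z\psi$ and $(\psi^*(\im M)\psi)'=-y\,\psi^*\psi$. So $\psi$ decays exponentially at $+\infty$ if $y>0$, and at $-\infty$ if $y<0$. Thus $M=m_+$ for $y>0$ and $M=-m_-$ for $y<0$, where $m_\pm$ are the Weyl matrices of $w$. Since $M$ is continuous across the real axis, $w$ is reflectionless on $D_{4\delta_0}\cap\R$. \qed

\textbf{6. Generalized $L^2$-conjecture and its converse.} In this section $v$ is given on $\R_+$ and extended by zero, and $\Omega$ is an open subset of $(0,\infty)$. We can now state the main result.

\begin{theorem}\label{main}
For any potential $v$ the following conditions are equivalent.

(a) $\ln\det h\in L^1_{\rm loc}(\Omega)$.

(b) $g_\phi\in H^1(\R_+)$ for all $\phi\in C_0^\infty(\Omega)$.

(c) The Riccati equation has an approximate solution in every $D$ such that $\overline D\cap\R\subset\Omega$.

(d) For every compact $K\subset\Omega$ there is a potential $w$ on the axis which is reflectionless on $K$ and satisfies $v-w\in L^2(\R_+)$.
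\end{theorem}

\textbf{Proof.} Lemma \ref{grad} gives (a)$\Rightarrow$(b), and Lemma \ref{appr} gives (b)$\Rightarrow$(c). Any compact $K\subset\Omega$ is contained in some $D$ with $\overline D\cap\R\subset\Omega$. So Theorem \ref{exact} gives (c)$\Rightarrow$(d). Lemma \ref{suff}, applied to small intervals, gives (d)$\Rightarrow$(a). \qed

\textbf{Remarks.} 1) Conditions (a), (c), (d) are equivalent for an arbitrary open set $\Omega\subset\R$. Indeed, they involve only compact parts of $\Omega$, and one can add a constant to $v$ and to the energy.

2) If $v$ is real, all the matrices constructed in sections 4 and 5 are symmetric. So $w$ is real as well.

3) It follows from (d) that $L^2$ perturbations preserve (\ref{S}), whatever the unperturbed potential is.

\medskip
We turn to decaying potentials. For real $\phi\in C_0^\infty(0,\infty)$ define the rapidly decreasing functions
\begin{equation*}
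\kappa_j(\ell)=\re\int\phi(\lambda)\Big(\frac i{2\sqrt\lambda}\Big)^{j+1}e^{i\ell\sqrt\lambda}\,d\lambda ,
\end{equation*}
and put
\begin{equation*}
P_{\phi,j}(x)=\int_{\R_+^j}\kappa_j\big(|x-s_1|+|s_1-s_2|+\dots+|s_j-x|\big)\,v(s_1)\cdots v(s_j)\,ds .
\end{equation*}

\begin{theorem}\label{born}
Let $v\in L^{2p}(\R_+)$, where $p\ge1$ is an integer. Then (\ref{S}) holds if and only if
\begin{equation*}
\sum_{j=1}^{p-1}(-1)^jP_{\phi,j}\in H^1(\R_+)\qquad\text{for all real }\phi\in C_0^\infty(\Omega).
\end{equation*}
\end{theorem}

\textbf{Proof.} Let $R$ be the resolvent for the potential $v$ on the axis, and let $F$ be the free resolvent. For $y>0$ the kernel of $F$ is $\frac i{2\sqrt z}e^{i\sqrt z|x-s|}$. We have
\begin{equation*}
R=\sum_{j=0}^{p-1}(-1)^j(Fv)^jF+(-1)^p(Fv)^pR .
\end{equation*}
The inequality $\|v\Lambda^{-1}\|_{\fS_{2p}}\le C\|v\|_{2p}$ holds by \cite[Theorem 4.1]{si}. Together with (\ref{lip}) and H\"older's inequality it gives
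\begin{equation*}
\|\Lambda(Fv)^pR\Lambda\|_{\fS_2}\le C|y|^{-p-1}.
\end{equation*}
By Lemmas \ref{hs} and \ref{bv}(a), the contribution of the last term of the expansion to $g_\phi$ belongs to $H^1$.

The term with $j=0$ contributes nothing, since $i/2\sqrt\lambda$ is purely imaginary. The other terms contribute $(-1)^jP_{\phi,j}$. Here one may pass to the limit under the integral over $s$, because integration by parts in $\lambda$ gives rapid decay in $\ell$ uniformly in $y$. Now use condition (b) of Theorem \ref{main}. \qed

For $p=1$ the sum is empty, and we recover the $L^2$ theorem of \cite{dk}, \cite{mv}. For $p=2$ the condition is linear in $v$.

\begin{theorem}\label{four}
Let $v\in L^4(\R_+)$. Then (\ref{S}) holds if and only if the distribution $\widehat v$ is locally square integrable on $\{\xi:\xi^2/4\in\Omega\}$. The latter condition is not sufficient for potentials in $L^q$ with $q>4$.
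\end{theorem}

\textbf{Proof.} We have $-P_{\phi,1}=\kappa*v$, where
\begin{equation*}
\kappa(t)=\int\phi(\lambda)\frac{\cos(2t\sqrt\lambda)}{4\lambda}\,d\lambda,\qquad\widehat\kappa(\xi)=\frac{\pi}{2|\xi|}\,\phi(\xi^2/4).
\end{equation*}
The function $\kappa*v$ is smooth and decays rapidly at $-\infty$ together with its derivative. Since $\widehat\kappa$ has compact support, $P_{\phi,1}\in H^1(\R_+)$ if and only if $\phi(\xi^2/4)\widehat v\in L^2$. By Theorem \ref{born} this proves the first statement.

To prove the second one, take $n=1$, $\Omega=(1/2,2)$ and $v=(1+x)^{-1/4}\cos x$. Then $v\in L^q$ for all $q>4$, and $\widehat v$ is smooth outside the points $\pm1$. So $P_{\phi,1}\in H^1$. For the potential $\cos x$ on the axis, direct integration shows that the diagonal of $(F\cos x)^2F$ equals
\begin{equation*}
c_0(z)+\frac{3i\cos2x}{8\sqrt z\,(z-1)(4z-1)} ,
\end{equation*}
where $c_0$ does not depend on $x$. In $P_{\phi,2}$ we freeze the factors $(1+s_l)^{-1/4}$ at $s_l=x$ and extend the integration to $\R^2$. This gives
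\begin{equation*}
P_{\phi,2}(x)=(1+x)^{-1/2}\Big({\rm const}+\frac\pi8\,\phi(1)\cos2x\Big)+O\big((1+x)^{-3/2}\big).
\end{equation*}
If $\phi(1)\ne0$, this function is not in $L^2$. By Theorem \ref{born} with $p=3$, condition (\ref{S}) fails. \qed

The example reflects the resonance of the sum of two frequencies. The last theorem shows that sums of frequencies are the only obstruction.

\begin{theorem}\label{sums}
Let $v\in L^q(\R_+)$, where $2\le q\le2p$ and $p$ is an integer. Let $\Xi=-\Xi$ be a compact set such that $\widehat v$ is square integrable outside every neighborhood of $\Xi$. Let $\Xi_p$ be the set of all sums $\xi_1+\dots+\xi_j$ with $\xi_l\in\Xi$ and $1\le j<p$. Then (\ref{S}) holds on $\{\lambda>0:2\sqrt\lambda\notin\Xi_p\}$.

In particular, if $\Xi$ is finite or countable, the a.c. spectrum of $H$ has multiplicity $n$ at almost every point of $[0,\infty)$.
\end{theorem}

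\textbf{Proof.} Fix $k_0>0$ with $2k_0\notin\Xi_p$. Take a real even cutoff function $\chi\in C_0^\infty(\R)$ equal to one near $\Xi$. We choose its support so close to $\Xi$ that no sum of fewer than $p$ points of this support equals $\pm2k_0$. Define $v_1$ by $\widehat v_1=\chi\widehat v$. Then $v_1\in L^{2p}\cap L^\infty$ and $v-v_1\in L^2$.

For $k=\sqrt z$ in a small complex neighborhood of $k_0$ we solve successively
\begin{equation*}
\mu_1'+2ik\mu_1=v_1,\qquad\mu_j'+2ik\mu_j=-\sum_{a+b=j}\mu_a\mu_b,\qquad1<j<p .
\end{equation*}
The Fourier transform of the $j$-th right-hand side is supported in the $j$-fold sum of the support of $\chi$. The symbol $i(\xi+2k)$ does not vanish there. So $\mu_j$ is the convolution of the right-hand side with a Schwartz function which depends analytically on $k$. By induction, $\mu_j\in L^{2p/j}\cap L^\infty$ and $\mu_j\to0$ as $x\to\infty$, uniformly in $k$.

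The function $M=ikI+\sum_{j<p}\mu_j$ is bounded, and $\im M\ge k_0/2$ for large $x$. If $p>1$, its residual is
\begin{equation*}
r=v_1-v+\sum_{a+b\ge p}\mu_a\mu_b\in L^2 .
\end{equation*}
If $p=1$, the residual is $-v\in L^2$. Thus $M$ is an approximate solution in a disc around $k_0^2$. By Theorem \ref{exact} and Lemma \ref{suff}, condition (\ref{S}) holds near $k_0^2$. \qed

The case $\Xi=\{0\}$ contains all the classes (\ref{J}), and it imposes no relation between the decay of the potential and its smoothness.

\begin{thebibliography}{99}

\bibitem{by} S. Becker, M. Yang, Lenses make many points: pure point spectrum disproves Simon's $L^2$ conjecture, arXiv:2610.31637.

\bibitem{bd} R. Bessonov, S. Denisov, A spectral Szeg\H{o} theorem on the real line, Adv. Math. 359 (2020), 106851.

\bibitem{daks} D. Damanik, R. Killip, B. Simon, Perturbations of orthogonal polynomials with periodic recursion coefficients, Ann. of Math. 171 (2010), 1931--2010.

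\bibitem{dk} P. Deift, R. Killip, On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials, Comm. Math. Phys. 203 (1999), 341--347.

\bibitem{de} S. Denisov, On a conjecture by Y. Last, J. Approx. Theory 158 (2009), 194--213.

\bibitem{dks} S. Denisov, A. Kiselev, Spectral properties of Schr\"odinger operators with decaying potentials, arXiv:math/0509668.

\bibitem{ds} E. Dinaburg, Ya. Sinai, The one-dimensional Schr\"odinger equation with a quasiperiodic potential, Funct. Anal. Appl. 9 (1975), 279--289.

\bibitem{gz} L. Golinskii, A. Zlato\v{s}, Coefficients of orthogonal polynomials on the unit circle and higher-order Szeg\H{o} theorems, Constr. Approx. 26 (2007), 361--382.

\bibitem{ka} D. Kaup, Closure of the squared Zakharov--Shabat eigenstates, J. Math. Anal. Appl. 54 (1976), 849--864.

\bibitem{k} R. Killip, Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum, Int. Math. Res. Not. 2002, no. 38, 2029--2061.

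\bibitem{ks} R. Killip, B. Simon, Sum rules and spectral measures of Schr\"odinger operators with $L^2$ potentials, Ann. of Math. 170 (2009), 739--782.

\bibitem{kv} R. Killip, M. Visan, KdV is well-posed in $H^{-1}$, Ann. of Math. 190 (2019), 249--305.

\bibitem{kos} S. Kotani, B. Simon, Stochastic Schr\"odinger operators and Jacobi matrices on the strip, Comm. Math. Phys. 119 (1988), 403--429.

\bibitem{ku} S. Kotani, N. Ushiroya, One-dimensional Schr\"odinger operators with random decaying potentials, Comm. Math. Phys. 115 (1988), 247--266.

\bibitem{lu} M. Lukic, Schr\"odinger operators with slowly decaying Wigner--von Neumann type potentials, J. Spectr. Theory 3 (2013), 147--169.

\bibitem{mnv} S. Molchanov, M. Novitskii, B. Vainberg, First KdV integrals and absolutely continuous spectrum for 1-D Schr\"odinger operator, Comm. Math. Phys. 216 (2001), 195--213.

\bibitem{mv} S. Molchanov, B. Vainberg, Schr\"odinger operators with matrix potentials. Transition from the absolutely continuous to the singular spectrum, J. Funct. Anal. 215 (2004), 111--129.

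\bibitem{npvy} F. Nazarov, F. Peherstorfer, A. Volberg, P. Yuditskii, On generalized sum rules for Jacobi matrices, Int. Math. Res. Not. 2005, no. 3, 155--186.

\bibitem{r} C. Remling, The absolutely continuous spectrum of one-dimensional Schr\"odinger operators, Math. Phys. Anal. Geom. 10 (2007), 359--373.

\bibitem{si} B. Simon, Trace Ideals and Their Applications, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{y} P. Yuditskii, Killip--Simon problem and Jacobi flow on GMP matrices, Adv. Math. 323 (2018), 811--865.

\end{thebibliography}

\end{document}
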